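\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Dqc}{D_{\mathrm{qc}}}

\title{Fourier--Mukai partners, $K$-trivial fibrations and rational connectedness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{MSC 2020: Primary 14F08; Secondary 14M22, 14D06, 14E05}

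\begin{document}

\begin{abstract}
We show that any two derived equivalent smooth complex projective varieties admit almost holomorphic fibrations over a common base, whose general fibres are derived equivalent and have torsion canonical bundle. Earlier results of this kind, due to Kawamata and Toda, require sections of a positive or negative power of the canonical bundle; ours has no such hypothesis. It follows that uniruledness, the numerical dimension of the canonical class, and dominating a given variety of general type are derived invariants in every dimension. As an application, we prove that rational connectedness is a derived invariant of threefolds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Much of the birational geometry of a smooth projective variety can be read from its derived category, provided that the canonical class has a sign. Bondal--Orlov~\cite{BO} recover $X$ from $D(X)$ when $K_X$ or $-K_X$ is ample. Kawamata~\cite{KawamataDK} recovers $X$ up to $K$-equivalence when one of these classes is big. Toda~\cite{Toda} restricts an equivalence to members of the systems $\vert mK_X\vert$, and uses this to describe the Fourier--Mukai partners of threefolds of positive Kodaira dimension. These arguments need sections of a power of the canonical bundle, and a uniruled variety may have none in either direction. One would nevertheless like to know whether the derived category detects rational curves. For instance, Lin--Zhang--Zhang~\cite[Conjecture~1.10]{LZZ} predict that a full exceptional collection forces rational connectedness. In this paper we ask whether uniruledness and rational connectedness pass to Fourier--Mukai partners.

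Let $\Phi\colon D(X)\to D(Y)$ be an equivalence between smooth complex projective varieties. The standard way to produce an equivalence that does not come from a $K$-equivalence is to take a fibration of $X$ by varieties with torsion canonical bundle, and to replace each fibre by a moduli space of sheaves on it; see Bridgeland--Maciocia~\cite{BMfibrations}. Our first main result shows that such a fibration is always present (see Section~\ref{sec:fibration} for the proof).

\begin{theorem}\label{thm:1}
Let $\Phi\colon D(X)\to D(Y)$ be an equivalence. There exist dense open subsets $X^\circ\subseteq X$ and $Y^\circ\subseteq Y$, a smooth affine variety $B$, and smooth projective surjections
\[
X^\circ\xrightarrow{\ f\ } B\xleftarrow{\ g\ } Y^\circ
\]
with connected fibres, such that:
\begin{enumerate}
\item[(i)] every fibre of $f$ and of $g$ has torsion canonical bundle;
\item[(ii)] for every point $b\in B$, closed or not, $\Phi$ induces an equivalence $D(X_b)\cong D(Y_b)$ that is linear over the residue field of $b$;
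\item[(iii)] if $V$ is a resolution of the closure of $X^\circ\times_BY^\circ$ in $X\times Y$, then the projections $p_V\colon V\to X$ and $q_V\colon V\to Y$ are surjective and satisfy $p_V^*K_X\sim_\QQ q_V^*K_Y$.
\end{enumerate}
\end{theorem}

\noindent Write $d=d(\Phi)$ for the dimension of the fibres. When $d=0$ the theorem says that $X$ and $Y$ are $K$-equivalent, and when $d=\dim X$ it says that $K_X$ is torsion. For surfaces, the three values of $d$ reflect the classification of partners by Bridgeland--Maciocia~\cite{BMsurfaces} and Kawamata~\cite{KawamataDK}, and Uehara's trichotomy~\cite{UeharaTri} by the dimension of supports of kernels. For the proof, we compose $\Phi$ and $\Phi^{-1}$ alternately and insert a high power of an ample line bundle at each step. This prevents cancellation, so the support of each composite kernel is exactly the composite of the supports. The base $B$ is then Campana's quotient~\cite{Campana} by the resulting equivalence relation.

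Kawamata compares the canonical classes on a component of the support of the kernel, but no component need dominate both varieties. The variety $V$ does, and this gives the following (see Section~\ref{sec:invariants}).

\begin{theorem}\label{thm:2}
Let $X$ and $Y$ be derived equivalent smooth complex projective varieties. Then:
\begin{enumerate}
\item[(i)] $X$ is uniruled if and only if $Y$ is uniruled;
\item[(ii)] $\kappa_\sigma(K_X)=\kappa_\sigma(K_Y)$ and $\kappa_\sigma(-K_X)=\kappa_\sigma(-K_Y)$, where $\kappa_\sigma$ is Nakayama's numerical dimension;
\item[(iii)] a variety of general type is dominated by $X$ if and only if it is dominated by $Y$.
\end{enumerate}
\end{theorem}

\noindent Statement (i) is what one expects from the derived invariance of the Kodaira dimension~\cite{Orlov} together with non-vanishing. Our proof uses neither non-vanishing nor the existence of minimal models.

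Rational connectedness is not a numerical property of the canonical class, so it needs a further argument. In dimension three, the main point is to rule out a partner that is birationally a conic bundle over an Enriques surface. Such a variety has no holomorphic forms, and its fundamental group gives no immediate contradiction, because the fundamental group is not a derived invariant~\cite{Schnell}. We exclude it by showing that an equivalence preserves the multiplicities of fibres.

\begin{theorem}\label{thm:3}
Let $\Phi\colon D(X)\to D(Y)$ be an equivalence with $X$ rationally connected. If $\dim X\leq 3$, or if $d(\Phi)\leq 1$, then $Y$ is rationally connected.
\end{theorem}

\noindent We do not decide whether rational connectedness is a derived invariant in dimension four or more. In those dimensions, Theorem~\ref{thm:2} shows that a partner of a rationally connected variety is uniruled and dominates no variety of general type of positive dimension.

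\smallskip

The paper is arranged as follows. Section~\ref{sec:supports} computes the supports of composite kernels. The common fibration is constructed in Section~\ref{sec:fibration}, and the consequences that hold in every dimension are drawn in Section~\ref{sec:invariants}. Section~\ref{sec:rc} treats multiple fibres and proves Theorem~\ref{thm:3}.

\medskip

\noindent\textbf{Conventions.}
Varieties are irreducible and defined over $\CC$, and $X$, $Y$ are always smooth and projective. We write $D(X)$ for the bounded derived category of coherent sheaves and $\Dqc(X)$ for the unbounded quasicoherent derived category. Functors between these categories are derived, and equivalences are exact and $\CC$-linear. The support of a complex is the union of the supports of its cohomology sheaves, with the reduced structure. A very general point is a closed point outside a countable union of proper closed subsets. We say that $X$ dominates $W$ if there is a dominant rational map $X\dashrightarrow W$.

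\section{Supports of kernels}\label{sec:supports}
This section recalls the basic properties of the kernel of an equivalence, and shows that supports of such kernels are closed under composition of relations.

\subsection{Kernels of equivalences}
Write $p$ and $q$ for the projections of $X\times Y$ to $X$ and $Y$. By Orlov's theorem, an equivalence $\Phi\colon D(X)\to D(Y)$ has the form $\Phi_P=q_*(p^*(-)\otimes P)$ for some $P\in D(X\times Y)$. Set $Z=\Supp P$. We use the following standard facts, for which see Huybrechts~\cite[Chapters~4--6]{Huybrechts}.
\begin{enumerate}
\item[(a)] The varieties have the same dimension $n$, and $P\otimes p^*\omega_X\cong P\otimes q^*\omega_Y$.
\item[(b)] The inverse of $\Phi$ has kernel $P^\vee\otimes q^*\omega_Y[n]$, whose support is again $Z$.
\item[(c)] The fibre $Z_x\subseteq Y$ of $Z$ over $x\in X$ equals $\Supp\Phi(\OO_x)$, and it is nonempty and connected. Similarly, the fibre $Z^y\subseteq X$ over $y\in Y$ is nonempty and connected.
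\end{enumerate}
The next lemma is Kawamata's argument from \cite{KawamataDK}. We need it for arbitrary subvarieties of $Z$, so we recall the proof.

\begin{lemma}\label{lem:kawamata}
Let $\nu\colon T\to X\times Y$ be a morphism from a normal variety, with image contained in the support of the kernel of an equivalence. Then $M=\nu^*(p^*\omega_X\otimes q^*\omega_Y^{-1})$ is a torsion line bundle.
\end{lemma}
\begin{proof}
Since $T$ is irreducible, its image lies in the support of a single cohomology sheaf $\mathscr{H}$ of the kernel. The ordinary pullback $\mathscr{G}$ of $\mathscr{H}$ to $T$ has rank $r>0$, and (a) gives $\mathscr{G}\otimes M\cong\mathscr{G}$. The torsion-free quotient of $\mathscr{G}$ is locally free outside a subset of codimension two. Taking determinants shows that $M^r$ is trivial outside this subset, and hence on $T$ by normality.
\end{proof}

\subsection{Composition without cancellation}
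For subsets $S\subseteq X\times Y$ and $T\subseteq Y\times W$, define
\[
T\circ S=\{(x,w) : (x,y)\in S\text{ and }(y,w)\in T\text{ for some }y\in Y\}.
\]
The support of a composite kernel may be far smaller than the composite of the supports, as the composition $\Phi^{-1}\circ\Phi$ shows. An ample twist removes the difference.

\begin{lemma}\label{lem:nocancel}
Let $X,Y,W$ be smooth projective varieties, let $P\in D(X\times Y)$ and $Q\in D(Y\times W)$, and let $L$ be ample on $Y$. For $m\gg0$, the functor $\Phi_Q\circ(-\otimes L^m)\circ\Phi_P$ has a kernel with support $\Supp Q\circ\Supp P$.
\end{lemma}
\begin{proof}
Let $h=\pr_{13}\colon X\times Y\times W\to X\times W$, and set $G=\pr_{12}^*P\otimes\pr_{23}^*Q$ and $A=\pr_2^*L$. The composite has kernel $h_*(G\otimes A^m)$. The support of a tensor product of perfect complexes is the intersection of their supports, so $h(\Supp G)=\Supp Q\circ\Supp P$.

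The line bundle $A$ is $h$-ample. For $m\gg0$, each of the finitely many nonzero sheaves $\mathscr{G}_i=\mathscr{H}^i(G)\otimes A^m$ is therefore relatively globally generated and has no higher direct images. The second property identifies the $i$th cohomology sheaf of $h_*(G\otimes A^m)$ with $R^0h_*\mathscr{G}_i$. The first property shows that this sheaf has support $h(\Supp\mathscr{G}_i)$.
\end{proof}

Return to the equivalence $\Phi$, and write $Z^t\subseteq Y\times X$ for the transpose of $Z$. For $k\geq1$ define closed subsets
\begin{equation}\label{eqn:RZ}
R_1=Z^t\circ Z=\bigcup_{y\in Y}Z^y\times Z^y,\qquad R_{k+1}=R_1\circ R_k,\qquad Z_k=Z\circ R_k.
\end{equation}
The set $R_1\subseteq X\times X$ is symmetric and contains the diagonal. Thus $R=\bigcup_kR_k$ is an equivalence relation on $X$, and its classes are connected by (c). Applying Lemma~\ref{lem:nocancel} repeatedly, together with (b), gives:

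\begin{corollary}\label{cor:Zk}
Each $Z_k$ is the support of the kernel of an equivalence $D(X)\to D(Y)$.
\end{corollary}

\section{The common fibration}\label{sec:fibration}
In this section we form the quotient of $X$ by $R$, show that $Y$ maps to the same quotient, and restrict the equivalence to the fibres.

\subsection{The base}
We use the following form of Campana's theorem~\cite{Campana}; see also Koll\'ar~\cite[Theorem~IV.4.16]{Kollar}.

\begin{theorem}[Campana]\label{thm:campana}
Let $X$ be a normal projective variety, let $S$ be projective, and let $U\subseteq X\times S$ be a closed subset that surjects onto $X$ and has connected fibres $U^s\subseteq X$. Call two points of $X$ equivalent if they are joined by a connected chain of the sets $U^s$. Then there exist a dense open subset $X^\circ\subseteq X$ and a proper surjection $f\colon X^\circ\to B$ whose very general fibre is an equivalence class.
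\end{theorem}

\begin{proposition}\label{prop:base}
There exist dense open subsets $X^\circ\subseteq X$ and $Y^\circ\subseteq Y$, and smooth projective surjections $f\colon X^\circ\to B$ and $g\colon Y^\circ\to B$ with connected fibres onto a smooth affine variety, such that the very general fibre of $f$ is a class of $R$ and
\begin{equation}\label{eqn:saturated}
Z\cap(X^\circ\times Y)=Z\cap(X\times Y^\circ)\subseteq X^\circ\times_BY^\circ.
\end{equation}
\end{proposition}
\begin{proof}
Apply Theorem~\ref{thm:campana} to $Z\subseteq X\times Y$ to obtain $f\colon X^\circ\to B$. Let $\Sigma$ be the set of points $x\in X^\circ$ for which some $(x,x')\in R_1$ has $x'\notin f^{-1}(f(x))$. Then $f(\Sigma)$ is constructible and misses the very general point of $B$, so it is not dense. After shrinking $B$ we may assume that $\Sigma$ is empty. Every set $Z^y$ that meets $X^\circ$ then lies in a single fibre of $f$.

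Set $Z^\circ=Z\cap(X^\circ\times Y)$ and $Y^\circ=q(Z^\circ)$. By the previous paragraph, $Y^\circ$ is the complement of the closed set $q\big(Z\setminus Z^\circ\big)$. Hence $Y^\circ$ is a nonempty open subset of $Y$, and $Z^\circ=Z\cap(X\times Y^\circ)$ is proper over it. Let $\Gamma$ be the reduced image of $(q,f\circ p)\colon Z^\circ\to Y^\circ\times B$. The projection $\Gamma\to Y^\circ$ is proper and bijective. Since $Y^\circ$ is normal and the characteristic is zero, it is an isomorphism. Thus $\Gamma$ is the graph of a morphism $g\colon Y^\circ\to B$, and \eqref{eqn:saturated} holds.

The scheme $Z^\circ$ is proper over $B$ and surjects onto $Y^\circ$, so $g$ is proper. Shrink $B$ again so that it is smooth and affine, and so that $f$ and $g$ are smooth. The very general fibre of $f$ is connected, hence so is every fibre. Finally, $g^{-1}(b)=q\big(Z\cap(f^{-1}(b)\times Y)\big)$ is nonempty and connected by (c).
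\end{proof}

\begin{proposition}\label{prop:fibreproduct}
The fibre product $X^\circ\times_BY^\circ$ is contained in $Z_k$ for some $k$.
\end{proposition}
\begin{proof}
Let $b\in B$ be very general, and take $x\in X_b$ and $y\in Y_b$. Any point $x'\in Z^y$ lies in $X_b$, so $(x,x')\in R_k$ and hence $(x,y)\in Z_k$ for some $k$. The closed points of $X^\circ\times_BY^\circ$ are therefore covered by the sets $Z_k$ together with the preimages of countably many proper closed subsets of $B$. The fibre product is smooth and connected, hence irreducible. Since $\CC$ is uncountable, it lies in one of the $Z_k$.
\end{proof}

\subsection{Restriction to fibres}
Passing from a condition on supports to a relative equivalence goes back to Toda~\cite{Toda}; see also Lieblich--Olsson~\cite{LO}. We give the version we need.

\begin{lemma}\label{lem:linear}
Let $U=\operatorname{Spec}A$ be a smooth affine variety. Let $X_U\subseteq X$ and $Y_U\subseteq Y$ be open subsets with flat projective surjections $f\colon X_U\to U$ and $g\colon Y_U\to U$ whose fibres are connected. Suppose that
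\[
Z\cap(X_U\times Y)=Z\cap(X\times Y_U)\subseteq X_U\times_UY_U.
\]
Then the restriction $P_U$ of $P$ to $X_U\times Y_U$ defines an $A$-linear equivalence $\Phi_U\colon D(X_U)\to D(Y_U)$. For every point $b\in U$, this induces an equivalence $D(X_b)\cong D(Y_b)$ that is linear over the residue field of $b$.
\end{lemma}
\begin{proof}
By the hypothesis on $Z$ and by (b), convolution of $P$ with the inverse kernel commutes with restriction to the given open subsets. Hence $P_U$ is invertible under convolution. It defines an equivalence $\Dqc(X_U)\to\Dqc(Y_U)$, which restricts to an equivalence $\Phi_U$ on compact objects.

We have $H^0(\OO_{X_U})=A=H^0(\OO_{Y_U})$, and these rings are the endomorphism rings of the structure sheaves of the two diagonals. Convolution with $P_U$ identifies each of them with $\End(P_U)$. There is therefore an automorphism $\sigma$ of $A$ such that $\Phi_U$ sends multiplication by $a$ to multiplication by $\sigma(a)$. For a closed point $x\in X_U$, the function $\sigma(a)-a(f(x))$ annihilates $\Phi_U(\OO_x)$, which is a nonzero complex supported over $f(x)$. Thus $\sigma(a)$ and $a$ agree at every closed point of $U$, so $\sigma$ is the identity.

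To restrict to fibres, regard $\Dqc(X_U)$ as a $\CC$-linear stable $\infty$-category. An $A$-linear structure on it is the same as a map of $\mathbb{E}_2$-algebras over $\CC$ from $A$ to its Hochschild cochains $\mathbf{R}\!\operatorname{Hom}(\OO_\Delta,\OO_\Delta)$; see \cite[Appendix~D.1]{Lurie}. This complex has no cohomology in negative degrees, so its connective cover is the discrete ring $H^0(\OO_{X_U})$. Such a map is therefore determined, up to contractible choice, by the ring homomorphism $A\to H^0(\OO_{X_U})$. The natural $A$-linear structure and the one transported from $Y_U$ induce the same homomorphism because $\sigma$ is the identity. So the equivalence is one of $A$-linear $\infty$-categories. Base change to the residue field of $b$ gives $\Dqc(X_b)\cong\Dqc(Y_b)$, by flatness and Ben-Zvi--Francis--Nadler~\cite[Theorem~1.2]{BZFN}. By the same theorem the equivalence and its inverse are given by kernels on $X_U\times_UY_U$. These push forward to perfect complexes on $X_U\times Y_U$, so they are bounded, coherent and of finite Tor-dimension over each factor. Their restrictions to the fibre over $b$ therefore preserve bounded coherent complexes.
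\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Take $f$ and $g$ from Proposition~\ref{prop:base}. By Proposition~\ref{prop:fibreproduct} and Corollary~\ref{cor:Zk}, the closure of $X^\circ\times_BY^\circ$ lies in the support of the kernel of an equivalence. This closure surjects onto $X$ and $Y$, so Lemma~\ref{lem:kawamata} applied to $V$ gives (iii). The same lemma applied to the smooth variety $X^\circ\times_BY^\circ$ gives $p^*\omega_X^r\cong q^*\omega_Y^r$ there, for some $r>0$. Restrict this isomorphism to $X_b\times\{y\}$ for a geometric point $y$ of $Y_b$. Since $\omega_X\vert_{X_b}\cong\omega_{X_b}$, we find that $\omega_{X_b}^r$ is trivial. The same argument applies to $Y_b$, which proves (i). Statement (ii) is Lemma~\ref{lem:linear} with $U=B$.
\end{proof}

\begin{remark}
The integer $d(\Phi)$ is the dimension of the very general class of $R$, so it depends only on $\Phi$. It is not determined by $X$ and $Y$. On an abelian variety, for example, it is $0$ for the identity and $\dim X$ for the equivalence defined by a Poincar\'e bundle.
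\end{remark}

\begin{example}
Uehara~\cite{UeharaEx} found rational elliptic surfaces $S$ and $S'$ that are derived equivalent but not isomorphic. Let $C$ be a curve of genus at least two, and consider the induced equivalence between $X=S\times C$ and $Y=S'\times C$. No nonzero power of $\omega_X$ has a section. Theorem~\ref{thm:1} nevertheless recovers the genus one fibrations of $X$ and $Y$ over $\mathbb{P}^1\times C$.
\end{example}

\section{Birational invariants in arbitrary dimension}\label{sec:invariants}
We now compare $X$ and $Y$ through the variety $V$ and the base $B$.

\subsection{Canonical classes and quotients of general type}

\begin{lemma}\label{lem:generaltype}
Every dominant rational map $h\colon X\dashrightarrow W$ to a variety of general type factors through $f$.
\end{lemma}
\begin{proof}
For very general $b\in B$, the closure $W_b$ of the image of $X_b$ contains a very general point of $W$. It is therefore either a point or a variety of general type. Suppose it has positive dimension. Resolve the map $X_b\dashrightarrow W_b$ and take its Stein factorisation. The base is again of general type. The general fibre has nonnegative Kodaira dimension because $\kappa(X_b)=0$. Additivity of the Kodaira dimension over a base of general type \cite[Theorem~3]{KawamataAb} gives $\kappa(X_b)\geq\dim W_b>0$, a contradiction. So $h$ contracts the very general fibre of $f$, and the result follows.
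\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
Pullback along a surjective morphism of smooth projective varieties preserves and reflects pseudo-effectivity, and it preserves $\kappa_\sigma$; see Nakayama~\cite[Chapters~II and~V]{Nakayama}. Statement (ii) therefore follows from Theorem~\ref{thm:1}(iii), and $K_X$ is pseudo-effective if and only if $K_Y$ is. By Boucksom--Demailly--P\u{a}un--Peternell~\cite{BDPP}, a smooth projective variety is uniruled precisely when its canonical class is not pseudo-effective. This proves (i). If $X$ dominates a variety $W$ of general type, then $B$ dominates $W$ by Lemma~\ref{lem:generaltype}, and hence so does $Y$. Exchanging $X$ and $Y$ gives (iii).
\end{proof}

\subsection{Fibres of dimension at most one}
When the fibres are points or curves, the relation between $X$ and $Y$ is much closer.

\begin{proposition}\label{prop:small}
If $d(\Phi)=0$, then $X$ and $Y$ are $K$-equivalent. If $d(\Phi)=1$, then each of $X$ and $Y$ dominates the other.
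\end{proposition}
\begin{proof}
If $d=0$ then $f$ and $g$ are isomorphisms, so $p_V$ and $q_V$ are birational, and Theorem~\ref{thm:1}(iii) is the assertion.

If $d=1$, then the generic fibres $C$ of $f$ and $C'$ of $g$ are curves of genus one that are derived equivalent over $\CC(B)$. Antieau--Krashen--Ward~\cite[Section~2]{AKW} show that in this situation $C'\cong\Pic^e_C$ for some integer $e$. Adding a multiple of the period of $C$, we may take $e\neq0$. The morphism $C\to\Pic^e_C$ sending $x$ to $\OO_C(ex)$ is then finite, so $X$ dominates $Y$. The converse follows by symmetry.
\end{proof}

The following corollary contains both cases of Kawamata's theorem, and it applies to many varieties for which neither $K_X$ nor $-K_X$ is pseudo-effective.

\begin{corollary}
Let $h\colon X\to W$ be a surjective morphism with connected fibres, where $W$ is a point or a variety of general type. If the general fibre of $h$ has big anticanonical class, then every Fourier--Mukai partner of $X$ is $K$-equivalent to $X$.
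\end{corollary}
\begin{proof}
Let $x\in X$ be very general, and let $F$ be the fibre of $h$ through $x$. The fibre $X_b$ of $f$ through $x$ lies in $F$ by Lemma~\ref{lem:generaltype}. We can write $-K_X\vert_F=-K_F$ as the sum of an ample $\QQ$-divisor and an effective $\QQ$-divisor that does not contain $x$. Thus $-K_X\vert_{X_b}$ is both big and torsion, so $X_b$ is a point. Now apply Proposition~\ref{prop:small}.
\end{proof}

\section{Rationally connected threefolds}\label{sec:rc}
It remains to understand equivalences for which $B$ is a curve. The first subsection holds in any dimension.

\subsection{Multiple fibres}
Assume that $\dim B=1$, and let $C$ be the smooth compactification of $B$.

\begin{lemma}\label{lem:curve}
The maps $f$ and $g$ extend to morphisms $X\to C$ and $Y\to C$ with connected fibres, and $Z\subseteq X\times_CY$. Moreover, $K_Y$ is numerically trivial on every fibre of $g$.
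\end{lemma}
\begin{proof}
A point of indeterminacy of $X\dashrightarrow C$ would lie in the closure of every general fibre. The fibres $X_b$ for $b\in B$ are closed and pairwise disjoint, so there is no such point. The extension has connected fibres by Stein factorisation, and $f^{-1}(B)=X^\circ$ because $X^\circ$ is proper over $B$. The same applies to $g$.

The closed set $p\big(Z\cap(X\times_CY)\big)$ contains $X^\circ$, so $Z_x$ meets $g^{-1}(f(x))$ for every $x\in X$. If $x\notin X^\circ$, then \eqref{eqn:saturated} shows that $Z_x$ lies in the finite union of fibres $Y\setminus Y^\circ$. Being connected, it lies in $g^{-1}(f(x))$. Hence $Z\subseteq X\times_CY$.

Finally, $X\times_CY$ is flat over $C$, so as a set it is the closure of $X^\circ\times_BY^\circ$. It therefore lies in some $Z_k$ by Proposition~\ref{prop:fibreproduct}. Given a curve $\Gamma\subseteq Y_t$ and a point $x\in X_t$, Lemma~\ref{lem:kawamata} applied to the normalisation of $\{x\}\times\Gamma$ gives $K_Y\cdot\Gamma=0$.
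\end{proof}

For $t\in C$, regard the fibres $X_t$ and $Y_t$ as divisors. The \emph{multiplicity} of a fibre is the greatest common divisor of its coefficients.

\begin{proposition}\label{prop:multiplicity}
For every $t\in C$, the fibres $X_t$ and $Y_t$ have the same multiplicity $m_t$.
\end{proposition}
\begin{proof}
By symmetry, it suffices to show that if $Y_t=mD$ for an integral divisor $D$, then $m$ divides the coefficient $\mu$ of each component $E$ of $X_t$. Choose an affine neighbourhood $U$ of $t$ and a function $s$ on $U$ with divisor $t$. By Lemma~\ref{lem:curve}, we may apply Lemma~\ref{lem:linear} to $X_U=f^{-1}(U)$ and $Y_U=g^{-1}(U)$. Set $F=\Phi_U(\OO_{X_U})$. Taking the cone of multiplication by $s$ gives
\[
\Phi_U(\OO_{X_t})\cong F\otimes\OO_{mD}.
\]

Let $G$ be the Grothendieck group of the complexes in $D(Y_U)$ that are supported on $Y_t$. The functor $\Phi_U^{-1}$ sends such a complex to one supported on $X_t$. Taking the alternating sum of the lengths of its cohomology sheaves at the generic point of $E$ defines a homomorphism $\lambda\colon G\to\ZZ$, and $\lambda(F\otimes\OO_{mD})=\mu$.

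Let $T$ be the automorphism of $G$ given by tensoring with $\OO(-D)$. We have $T^m=1$, because $\OO(-mD)$ is trivial on $Y_U$. Also $T-1$ lowers the filtration of $G$ by dimension of support, so $T$ is unipotent. Hence $T$ is the identity on $G\otimes\QQ$, and $\lambda\circ T=\lambda$. The sheaf $\OO_{mD}$ has a filtration with quotients $\OO_D(-jD)$ for $0\leq j<m$. Therefore
\[
\mu=\sum_{j=0}^{m-1}\lambda\big(T^j[F\otimes\OO_D]\big)=m\,\lambda(F\otimes\OO_D),
\]
as required.
\end{proof}

\begin{lemma}\label{lem:vertical}
Let $M$ be a line bundle on $Y$ that is trivial on the general fibre of $g$ and numerically trivial on every fibre. Then $M\cong\OO_Y(\sum_ta_tY_t)$ for a finite sum with $a_t\in\frac{1}{m_t}\ZZ$.
\end{lemma}
\begin{proof}
The sheaf $R^0g_*M$ has rank one, and a rational section of it shows that $M\cong\OO_Y(D)$ for a divisor $D$ supported on fibres. Zariski's lemma, applied on a general complete intersection surface in $Y$, shows that $D$ is a rational combination of whole fibres. Since $D$ is integral, the coefficient of $Y_t$ lies in $\frac1{m_t}\ZZ$.
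\end{proof}

\begin{proposition}\label{prop:torsion}
Assume that $\dim B=1$ and that every numerically trivial line bundle on $X$ is trivial. Let $N$ be a numerically trivial line bundle on $Y$ with $N\vert_{Y_b}\cong\omega_{Y_b}$ for general $b\in B$. Then $N$ is trivial.
\end{proposition}
\begin{proof}
Lemmas~\ref{lem:curve} and \ref{lem:vertical} give $\omega_Y\otimes N^{-1}\cong\OO_Y(\sum a_tY_t)$ with $a_t\in\frac1{m_t}\ZZ$. The divisor $D=\sum a_tX_t$ is integral by Proposition~\ref{prop:multiplicity}. Since $f\circ p_V=g\circ q_V$, Theorem~\ref{thm:1}(iii) gives
\[
p_V^*(K_X-D)\equiv q_V^*\Big(K_Y-\sum a_tY_t\Big)\equiv0.
\]
As $p_V$ is surjective, $K_X-D$ is numerically trivial and hence linearly equivalent to zero. It follows that $\omega_{X_b}$ is trivial for general $b$. The Serre functor of $D(X_b)$ is then a shift, so $\omega_{Y_b}$ is trivial by Theorem~\ref{thm:1}(ii).

Thus $N$ is itself trivial on the general fibre, and Lemma~\ref{lem:vertical} gives $N\cong\OO_Y(\sum c_tY_t)$ with $c_t\in\frac1{m_t}\ZZ$. We have $\sum c_t=0$ because $N$ is numerically trivial. Using Proposition~\ref{prop:multiplicity} once more, $\sum c_tX_t$ is an integral and numerically trivial divisor on $X$, so it is the divisor of a rational function. This function is constant on the general fibre of $f$, so it equals $f^*\varphi$ for some $\varphi\in\CC(C)$ with divisor $\sum c_t\,t$. Then $\sum c_tY_t$ is the divisor of $g^*\varphi$, and $N$ is trivial.
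\end{proof}

\subsection{Excluding an Enriques quotient}
Recall that a smooth projective rationally connected variety is simply connected and has no nonzero holomorphic forms of positive degree. In particular, every numerically trivial line bundle on it is trivial. Recall also that every smooth projective variety $Y$ has a maximal rationally connected fibration $\pi\colon Y\dashrightarrow W$. This map restricts to a proper morphism on a dense open subset \cite[Section~IV.5]{Kollar}, and its base is not uniruled by Graber--Harris--Starr~\cite{GHS}.

\begin{proof}[Proof of Theorem~\ref{thm:3}]
If $d(\Phi)\leq1$, then $X$ dominates $Y$ by Proposition~\ref{prop:small}, so $Y$ is rationally connected. Otherwise $\dim X\geq2$, so $K_X$ is not torsion and $d(\Phi)<\dim X$. The only remaining case is $\dim X=3$ and $d(\Phi)=2$, in which $B$ is a curve.

Let $\pi\colon Y\dashrightarrow W$ be the maximal rationally connected fibration, with $W$ smooth and projective. Theorem~\ref{thm:2}(i) shows that $Y$ is uniruled, so $\dim W\leq2$. Derived equivalent threefolds have the same Hodge numbers by Popa--Schnell~\cite{PS}, so
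\begin{equation}\label{eqn:noforms}
H^0(Y,\Omega^1_Y)=H^0(Y,\Omega^2_Y)=0.
\end{equation}
Since $W$ is not uniruled, it cannot be a curve. Suppose that it is a surface, which we may take to be minimal.

A general fibre $\Gamma$ of $\pi$ is a complete rational curve with $K_Y\cdot\Gamma=-2$. By Lemma~\ref{lem:curve} it lies in no fibre of $g$, so it meets every fibre. Hence $Y_b$ dominates $W$ for $b\in B$, and $\kappa(W)\leq\kappa(Y_b)=0$. As $W$ is not uniruled, its Kodaira dimension is zero. By \eqref{eqn:noforms} and the classification of surfaces, $W$ is an Enriques surface.

The map $\pi$ is defined outside a subset of codimension two. Hence $\pi^*\omega_W$ extends to a line bundle $N$ on $Y$ with $N^2\cong\OO_Y$, and pullback of forms extends to a nonzero homomorphism $N\to\Omega^2_Y$. By \eqref{eqn:noforms}, the bundle $N$ is nontrivial. On the other hand, the composite
\[
N\vert_{Y_b}\longrightarrow\Omega^2_Y\vert_{Y_b}\longrightarrow\omega_{Y_b}
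\]
is nonzero, because $Y_b\dashrightarrow W$ is dominant. A nonzero homomorphism between torsion line bundles on a smooth projective variety is an isomorphism, so $N\vert_{Y_b}\cong\omega_{Y_b}$. Proposition~\ref{prop:torsion} now shows that $N$ is trivial, a contradiction. Thus $W$ is a point, and $Y$ is rationally connected.
\end{proof}

\begin{remark}
The proof uses dimension three in two ways. It forces $B$ to be a curve once $d(\Phi)\geq2$, and it forces the fibres of $g$ to be generically finite over $W$, so that $N$ restricts to their canonical bundle. For a rationally connected fourfold, the cases left open by Theorem~\ref{thm:3} are those with $d(\Phi)=2$ and $d(\Phi)=3$.
\end{remark}

\end{document}
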